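\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent\textsc{Step #1.}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Boundary data with no smooth Yang--Mills extension]{Topologically trivial boundary data\\ with no smooth Yang--Mills extension\\ exist in every dimension above four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Dirichlet problem for the Yang--Mills equation may have no smooth solution, minimizing or not, although the boundary connection is smooth and its bundle is trivial. This happens
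\begin{enumerate}
\item[(i)] for every compact connected non-abelian group, on a smooth domain in $\R^5$ diffeomorphic to a ball, and on the unit ball of $\R^6$;
\item[(ii)] for $SU(2)$ and every $n\ge6$, both on the unit ball of $\R^n$ and on hyperbolic $n$-space, for a set of data which is open in $C^1$ and dense in $W^{1,p}$, $1\le p<(n-1)/2$.
\end{enumerate}
The bound on the dimension is sharp: by a theorem of Marini, a smooth solution always exists in dimension four.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with critical points of the Yang--Mills integral
\[
\int_\Omega|F|^2\,dx,\qquad F=F_A=dA+A\wedge A,
\]
with prescribed boundary values. Here $\Omega\subset\R^n$ is a smooth domain whose closure is diffeomorphic to a closed ball, $G$ is a compact connected group of unitary matrices, and the connection $A$ is a one-form with values in the Lie algebra $\mathfrak g$ of $G$. Given a smooth connection $\eta$ on $\partial\Omega\times G$, one looks for a solution of
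\begin{equation}\label{YM}
\left\{
\begin{array}{l}
d_A^*F_A=0\quad\text{in }\Omega,\\
\text{the pull-back of $A$ to $\partial\Omega$ is gauge equivalent to }\eta.
\end{array}\right.
\end{equation}
A connection on a nontrivial bundle over $\partial\Omega$ has no smooth extension of any kind. The question is whether this is the only obstruction to the existence of a smooth solution. We show that it is not, as soon as $n\ge5$.

We first recall what is known. For abelian $G$ the problem is linear and is solved by Hodge theory. For $n=4$ and arbitrary $G$, Marini \cite{Ma} proved that \eqref{YM} always has a solution which is smooth up to the boundary. On the five-dimensional ball, Petrache and Rivi\`ere \cite{PR} found minimizers in a class of weak connections and proved that their interior singularities are isolated. A singular minimizer is given in \cite{Pe}; its boundary bundle is nontrivial. The same problem on hyperbolic space, with $\eta$ prescribed at infinity, appears in Witten's paper on holography \cite{W}. Witten expected it to be solvable for small $\eta$, and this was confirmed by Usula \cite{U}.

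For harmonic maps from $\BB^3$ to $\S^2$, the corresponding question is due to Schoen. Hardt and Lin \cite{HL} found data of degree zero for which all minimizers are singular, and Mazowiecka and Strzelecki \cite{MS} proved that such data are dense in $W^{1,p}$, $p<2$. Nevertheless, according to a recent preprint of Tao, Zhou and Zou \cite{TZZ}, every smooth datum of degree zero has some smooth harmonic extension. Singularities of minimizers therefore do not decide the matter, and one has to control \emph{all} critical points. Our results are the following.

\begin{thm}\label{five}
There is a smooth domain $\Omega\subset\R^5$, with closure diffeomorphic to a closed ball, such that for every non-abelian $G$ there is a smooth connection $\eta$ on $\partial\Omega\times G$ for which \eqref{YM} has no solution $A\in C^\infty(\overline\Omega)$.
\end{thm}

In higher dimensions the domain can be the unit ball $\BB^n$, and a small perturbation of arbitrary data destroys all smooth solutions.

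\begin{thm}\label{high}
Assume that $4\le m\le n-2$, $\pi_m(G)\ne0$ and $1\le p<(m+1)/2$. For all $\eps,\Lambda>0$ and every spherical cap $U\subset\S^{n-1}$ there is a smooth $\mathfrak g$-valued one-form $\beta$ on $\S^{n-1}$ such that
\begin{enumerate}
\item[(i)] $\beta$ is supported in $U$ and $\|\beta\|_{W^{1,p}}<\eps$;
\item[(ii)] if $\eta=\eta_0+\beta$, with $\eta_0$ smooth and $\|\eta_0\|_{C^1}\le\Lambda$, then \eqref{YM} has no solution $A\in C^\infty(\BB^n)\cap C^1(\overline{\BB}{}^n)$, either for the Euclidean or for the hyperbolic metric of $\BB^n$.
\end{enumerate}
\end{thm}

In Remark~\ref{six} we add an example on $\BB^6$ for every non-abelian $G$. Since $\pi_5(SU(r))\ne0$ for $r\ge2$, and $\pi_m(SU(2))\neq0$ for all $m\ge3$ by Ivanov, Mikhailov and Wu \cite{IMW}, we arrive at the following statement.

\begin{cor}
For $G=SU(r)$, $r\ge2$, smooth solvability of \eqref{YM} fails in every dimension $n\ge5$. For $G=SU(2)$, $\Omega=\BB^n$, $n\ge6$ and $1\le p<(n-1)/2$, the data with no smooth solution contain a $C^1$-open and $W^{1,p}$-dense subset of the space of smooth data.
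\end{cor}

The domain in Theorem~\ref{five} is not convex, and our proof needs this. We do not know whether \eqref{YM} is always smoothly solvable on the round ball $\BB^5$.

The main new ingredient is Theorem~\ref{wall}: a smooth Yang--Mills field cannot contain a thin string of instantons which runs along a concave part of the boundary. We prove it by an excess decay argument in the manner of Allard \cite{Al}. The concavity makes the excess decay at every scale, so that the string would have thickness zero. To deduce Theorem~\ref{five}, we place two small instantons at the ends of a bent tube and show that every solution joins them by such a string. For Theorem~\ref{high} we use the dipoles of \cite{HL} and the technique of inserting them into arbitrary data, as in \cite{MS}. Energy comparison, which is available only for minimizers, is replaced throughout by identities of Pohozaev type, cf.\ Price \cite{Pr} and Karcher and Wood \cite{KW}.

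\smallskip
We close with notation. $B(z,r)$ is a Euclidean ball, intersected with the domain under consideration. We fix an invariant inner product on $\mathfrak g$, and in an orthonormal frame of a metric $g$ we put
\[
|F|^2=\sum_{i<j}|F_{ij}|^2,\qquad T_{ij}=|F|^2\delta_{ij}-2\sum_l\ip{F_{il},F_{jl}}.
\]
The tensor $T$ has trace $(n-4)|F|^2$, and it is divergence free if $A$ is Yang--Mills. Hence, for every Lipschitz vector field $X$,
\begin{equation}\label{poh}
\int_\Omega\ip{T,\nabla X}_g\,dv_g=\int_{\partial\Omega}T(X,\nu),\qquad\text{where } \ip{T,\nabla X}_g=\tfrac12\ip{T,L_Xg}_g
\end{equation}
and $\nu$ is the outer normal. If $F_\top$ and $X_\top$ denote the tangential parts, then
\begin{equation}\label{bdry}
T(X,\nu)=(X\cdot\nu)\big(|F_\top|^2-|\iota_\nu F|^2\big)-2\ip{\iota_{X_\top}F_\top,\iota_\nu F}\le\frac{|X|^2}{X\cdot\nu}\,|F_\top|^2,
\end{equation}
the inequality being valid where $X\cdot\nu>0$. At points where $F_\top=0$ we have simply $T(X,\nu)=-(X\cdot\nu)|F|^2$.

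\section{Pressing an instanton against a wall}

In this section $n=5$, and $G$ is simple and simply connected. Let $\cs(A)$ be the Chern--Simons form, so that $d\cs(A)=\ip{F\wedge F}$. The inner product can be normalized so that the closed three-form $\Xi=\cs(\text{Maurer--Cartan form})$ on $G$ has integer periods, while the basic instanton of a suitable subgroup $SU(2)\subset G$ has $\int|F|^2=\int\ip{F\wedge F}=1$; see \cite[Section~8]{AHS}.

In coordinates $(t,x)\in\R\times\R^4$ we write
\[
F=dt\wedge E+H,\qquad \ip{H\wedge H}=q\,dx_1\wedge\dots\wedge dx_4,\qquad\text{so that } |q|\le|H|^2 .
\]
Here and in Section~3, norms and integrals are Euclidean in the coordinates unless a metric is indicated. Two formulas will be used repeatedly. First, let $g=w^2dt^2+dx^2$ with $w=1+\kappa(t)x_1$, and let $X_0=\sum x_i\partial_{x_i}$. Then $\frac12L_{X_0}g=\kappa x_1w\,dt^2+dx^2$, and therefore
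\begin{equation}\label{virial}
\ip{T,\nabla X_0}_g=\frac{2|E|^2}{w^2}+\frac{\kappa x_1}{w}\Big(|H|^2-\frac{|E|^2}{w^2}\Big).
\end{equation}
Second, $\ip{F\wedge F}$ is closed. If $\phi=\phi(x)$, and $\phi F_\top=0$ on the lateral boundary of a region between two slices, Stokes' theorem gives
\begin{equation}\label{transport}
\Big|\int_{\{t=t_2\}}\phi q\,dx-\int_{\{t=t_1\}}\phi q\,dx\Big|\le C\int_{\{t_1<t<t_2\}}|\nabla\phi|\,|E|\,|H| .
\end{equation}

For $k>0$ we equip the half-space $\{x_1\ge0\}$ with the flat metric
\[
g_k=(1+kx_1)^2dt^2+dx^2 .
\]
It describes the exterior of a cylinder of radius $1/k$. We call $\{x_1=0\}$ the \emph{wall}. Fix a cutoff function $0\le\psi\le1$ on $\R^4$, equal to $1$ on $\{|x|\le\frac18\}$ and supported in $\{|x|<\frac14\}$.

\begin{defi}
A \emph{wall solution} is a Yang--Mills connection for $g_k$ which is smooth up to the wall and has $F_\top=0$ there. Coordinates $(s,y)\in\R\times\R^4$ are \emph{admissible} if they arise from $(t,x)$ by an orientation preserving Euclidean motion with $y_1=x_1$; their \emph{tilt} is $|ds-dt|$. In such coordinates we define $E,H,q$ as above, and set
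\begin{gather*}
Z_r=\{|s|\le r,\ |y|\le r,\ y_1\ge0\},\\
e(r)=\frac1{r^3}\int_{Z_r}|y|^2|F|^2,\qquad Q(r)=\int_{\{s=0\}}\psi(y/r)\,q\,dy .
\end{gather*}
\end{defi}

The dilation which takes $Z_r$ to $Z_1$ preserves the excess $e$ and the charge $Q$, and replaces $k$ by $kr$.

\begin{thm}\label{wall}
There are $\delta,k_0>0$ such that for $0<k\le k_0$ no wall solution on $Z_1$ satisfies, in the coordinates $(t,x)$, all of the following conditions:
\begin{itemize}
\item[(a)] $e(1)\le k^3$;
\item[(b)] $|Q(1)-1|\le\delta/2$;
\item[(c)] $\int_{B(z,\rho)}|F|^2\le(2+\delta)\rho$ whenever $z$ lies on the wall and $B(z,\rho)\subset Z_1$.
\end{itemize}
\end{thm}

\subsection{Auxiliary lemmas}
From now on $k$ is sufficiently small, and constants do not depend on it. The first lemma adapts to the wall the monotonicity formula \cite{Pr}, the small energy estimate \cite{Na,Sch}, and the refined Kato inequality, which R{\aa}de \cite{Ra} used for decay estimates in dimension four.

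\begin{lem}\label{basic}
There are $\eps_0,L,C>0$ such that every wall solution on $Z_1$ has the following properties.
\begin{itemize}
\item[(i)] If $\rho<R$ and $B(z,R)\subset Z_1$, then $\rho^{-1}\int_{B(z,\rho)}|F|^2\le(1+Ck)R^{-1}\int_{B(z,R)}|F|^2$.
\item[(ii)] Where $F\ne0$, the function $f=e^{Lky_1}|F|_{g_k}^{2/3}$ satisfies
\[
\mathcal Lf:=\Delta_{g_k}f+V\cdot\nabla f+C(|F|+k)f\ge0
\]
with a vector field $V$ such that $|V|\le Ck$. Moreover, $\partial_{y_1}f>0$ at such points of the wall.
\item[(iii)] If $B(z,R)\subset Z_1$ and $\int_{B(z,R)}|F|^2\le\eps_0R$, then $|F(z)|^2\le CR^{-5}\int_{B(z,R)}|F|^2$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $I(r)$ be the $g_k$-energy in the ball of radius $r$ about $z$ for the constant metric $g_k(z)$. Apply \eqref{poh} on this ball to the position field centered at $z$. On the wall $X\cdot\nu\ge0$, so the wall contributes a nonpositive term. Since $|\partial g_k|\le Ck$, we obtain $rI'(r)\ge(1-Ckr)I(r)$. This gives (i), because the metrics involved agree up to a factor $1+O(k)$.

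(ii) We compute with $g_k$. In any orthonormal frame, the Yang--Mills equation and the Bianchi identity give, for $j,l\ge2$,
\[
\nabla_1F_{1j}=-\sum_{i\ne1,j}\nabla_iF_{ij},\qquad\nabla_1F_{jl}=\nabla_jF_{1l}-\nabla_lF_{1j}.
\]
Each right-hand side has at most three terms, and no component of $\nabla F$ occurs twice. Thus $|\nabla_1F|^2\le3\sum_{i\ge2}|\nabla_iF|^2$. Choosing $e_1$ parallel to $\nabla|F|$, we get $|\nabla F|^2\ge\frac43|\nabla|F||^2$. The Bochner inequality $\frac12\Delta|F|^2\ge|\nabla F|^2-C|F|^3$ now yields $\Delta|F|^{2/3}\ge-C|F|^{5/3}$.

On the wall $F_\top=0$, so that, with sums over tangential indices,
\[
\tfrac12\partial_\nu|F|^2=\sum_j\ip{F_{\nu j},\nabla_\nu F_{\nu j}}=-\sum_{i,j}\ip{F_{\nu j},\nabla_iF_{ij}} .
\]
There $\nabla_iF_{ij}$ is a contraction of $F$ with the second fundamental form, which is $O(k)$. Hence $|\partial_\nu|F|^2|\le Ck|F|^2$, and (ii) follows for large $L$.

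(iii) Let $z_0$ maximize $(R/2-|z_0-z|)^2|F(z_0)|$ over the closure of $B(z,R/2)$. Put $M=|F(z_0)|$ and $r=\frac12(R/2-|z_0-z|)$; we may assume that both are positive. Then $|F|\le4M$ on $B(z_0,r)$. Let $r'=\min(r,M^{-1/2})$. By (ii), the even reflection of the smooth function $f^3$ is a weak subsolution of a uniformly elliptic equation, with coefficients bounded at the scale $r'$. The mean value inequality and (i) give
\[
(r')^4M^2\le\frac C{r'}\int_{B(z_0,r')}|F|^2\le\frac CR\int_{B(z,R)}|F|^2 .
\]
If $C\eps_0<1$, this forces $r'=r$. Since $R^2|F(z)|\le16r^2M$, we are done.
\end{proof}

\begin{lem}\label{tail}
There is $\eps_1\in(0,1)$ with the following property. Let $0<r_0<R\le1$ and $b>0$. Suppose that a wall solution satisfies, in admissible coordinates,
\[
|F|\le\eps_1|y|^{-2}\quad\text{and}\quad|F|^2\le b|y|^{-7}\qquad\text{on } Z_R\cap\{|y|\ge r_0\}.
\]
Then, on the part of this set where $|s|\le R/2$,
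\[
|F|^2\le Cr_0^{19/10}|y|^{-59/10}+CbR^{-69/10}|y|^{-1/10}.
\]
\end{lem}

\begin{proof}
Let $\gamma=1/30$, let $\rho_\pm$ be the distance to the point $(\pm R,0)$, and set
\[
\Psi=r_0^{2/3-\gamma}|y|^{\gamma-2}+b^{1/3}|y|^{-\gamma}\big(\rho_+^{\gamma-7/3}+\rho_-^{\gamma-7/3}\big).
\]
For the Euclidean Laplacian of $\R^5$,
\[
\Delta\big(|y|^{-a}\rho_\pm^{-c}\big)=-\Big(\frac{a(2-a)}{|y|^2}+\frac{c(3-c-2a)}{\rho_\pm^2}\Big)|y|^{-a}\rho_\pm^{-c}.
\]
Hence $\Delta\Psi\le-\gamma|y|^{-2}\Psi$. We also have $|\nabla^j\Psi|\le C|y|^{-j}\Psi$ for $j=1,2$. So $\mathcal L\Psi<0$ if $\eps_1$ and $k$ are small. Moreover, $\partial_{y_1}\Psi=0$ on the wall. By Lemma~\ref{basic}(ii), which is a pointwise statement, a positive maximum of $f/\Psi$ can be attained only where $|y|=r_0$, $|y|=R$ or $|s|=R$. At these points $f\le C\Psi$, by the first hypothesis in the first case and by the second hypothesis in the other two. Thus $|F|^2\le C\Psi^3$ everywhere, which is the claim.
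\end{proof}

The next lemma concerns arbitrary connections in four dimensions. It expresses the charge through the holonomy in one direction, as in Atiyah and Manton \cite{AM}. Put $K=[0,\frac14]\times[-\frac14,\frac14]^3$.

\begin{lem}\label{integer}
Let $a$ be a smooth connection on $K$ with curvature $H$. Suppose that $a$ is flat on the face $\{y_1=0\}$ and that $|H|\le b\le1$ on the face $\{y_1=\frac14\}$. Put $I=\int_0^{1/4}|H|\,dy_1$. Then, for every rectangular box $S\subset[-\frac14,\frac14]^3$,
\[
\dist\Big(\int_{[0,1/4]\times S}\ip{H\wedge H},\ \Z\Big)\le C\int_{\partial S}I^2+Cb^2 .
\]
\end{lem}

\begin{proof}
Choose a gauge in which $a_1=0$, and $a=0$ on the bottom face. Then $\partial_1a_j=H_{1j}$, so $|a|\le I$. The integral in question equals the integral of $\cs(a)$ over the boundary of $[0,\frac14]\times S$. The bottom contributes nothing. On the vertical faces the cubic term of $\cs(a)$ vanishes and $|\cs(a)|\le C|a||H|$, so they contribute at most $C\int_{\partial S}I^2$.

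On the top face the exponential gauge gives $a=W^{-1}a'W+W^{-1}dW$ with $|a'|\le Cb$. Hence $|dW|\le C(I+b)$, $|\cs(a')|\le Cb^2$, and
\[
\cs(a)=W^*\Xi+\cs(a')\pm d\ip{a'\wedge dW\,W^{-1}} .
\]
Up to an admissible error we are left with $\pm\int_SW^*\Xi$. We may assume that $\int_{\partial S}|dW|^2$ is small, since otherwise the assertion is trivial. By the isoperimetric inequality \cite{FF}, the cycle $W_\#\partial S$ then bounds an integral current in $G$ of mass at most $C\int_{\partial S}|dW|^2$. This current differs from $W_\#S$ by an integral cycle, and $\Xi$ has integer periods.
\end{proof}

\subsection{Decay of the excess}

\begin{lem}\label{decay}
There are $\delta,\theta,k_1\in(0,\frac18)$ and $C$ with the following property. Let $0<k\le k_1$. Suppose that a wall solution satisfies {\rm(a)}, {\rm(c)} and $|Q(1)-1|\le\delta$ in admissible coordinates of tilt at most $\delta$. Then there are new admissible coordinates, obtained from the old ones by a motion within $Ck^{3/2}$ of the identity, whose excess and charge satisfy
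\[
e'(\theta)\le(\theta k)^3,\qquad|Q'(\theta)-Q(1)|\le Ck^3 .
\]
\end{lem}

\begin{proof}
We shall choose first $\delta$, then $\theta$, and finally $k_1$. The symbol $o(\cdot)$ refers to $k\to0$. Put
\[
\tau=k^{1/3},\qquad\varrho=k^{8/5}.
\]
By (a) and Lemma~\ref{basic}(iii), applied to balls of radius $|y|/10$, there is $C_1\ge1$ such that
\begin{equation}\label{far}
|F|^2\le Ck^3|y|^{-7}\qquad\text{on }Z_{3/4}\cap\{|y|\ge C_1k\}.
\end{equation}
Together with \eqref{transport}, this gives
\begin{equation}\label{one}
\Big|\int\psi q\,dy-1\Big|\le2\delta,\qquad\Big|\int_Kq\,dy-1\Big|\le2\delta\qquad\text{for all }|s|\le\tfrac12 .
\end{equation}

\step1 We first use the concavity of the wall. Let $X_0=\sum y_i\partial_{y_i}$. The metric $g_k$ differs from $(1+ky_1)^2ds^2+dy^2$ by $O(\delta ky_1)$, and so do their Lie derivatives along $X_0$. For small $\delta$, formula \eqref{virial} therefore gives
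\[
\ip{T,\nabla X_0}_{g_k}\ge|E|^2+\tfrac12ky_1|F|^2 .
\]
Apply \eqref{poh} to $\zeta(s)^2\chi(y)X_0$, where $\zeta,\chi$ are cutoff functions whose product is supported in $Z_1$ and equals $1$ on $Z_{1/2}$. This field is tangent to the wall, so there is no boundary term. The terms containing derivatives of the cutoffs are bounded by $C\zeta\chi|y||E||F|+C|y|^2|F|^2$. By Young's inequality and (a),
\begin{equation}\label{cacc}
\int_{Z_{1/2}}\big(|E|^2+ky_1|F|^2\big)\le Ck^3 .
\end{equation}
(The moment $\int y_1|F|^2$ has a counterpart in \cite[Section~3]{TZZ}, where it is used for minimizers near a convex boundary.)

\step2 Fix $|s_0|\le\frac13$ and let $J=[s_0-\tau,s_0+\tau]$. We claim that there is $\xi=\xi(s_0)\in\R^4$, with $\xi_1=0$ and $|\xi|\le k$, such that
\begin{equation}\label{tube}
\int_{\{|y-\xi|<\varrho\}}|H(s,y)|^2\,dy\ge1-C\delta\qquad\text{for all }s\in J.
\end{equation}
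On the part of $J\times K$ outside $B((s_0,0),(1+\delta)\tau)$ we have $|y|^2\ge\delta\tau^2$. So (a) and (c) imply
\begin{equation}\label{slab}
\int_{J\times K}|F|^2\le(2+\delta)(1+\delta)\tau+\frac{k^3}{\delta\tau^2}\le2\tau(1+3\delta).
\end{equation}
By \eqref{one}, $\int_K|H|^2\ge1-2\delta$ on each slice. Chebyshev's inequality, \eqref{cacc} and \eqref{slab} provide a slice $s_1\in J$ on which
\[
\int_K|H|^2\le1+C\delta,\qquad\int_Ky_1|H|^2\le Ck^{5/3}.
\]
We work on this slice. By the Cauchy--Schwarz inequality with weight $k^{5/3}+y_1$, the function $I$ of Lemma~\ref{integer} satisfies
\[
\int_{[-1/4,1/4]^3} I^2\le Ck^{5/3}|\log k|=o(\varrho).
\]
For $i\in\{2,3,4\}$ consider the nondecreasing function $P(a)=\int_{K\cap\{y_i<a\}}|H|^2$. Since $|H|^2-q$ is nonnegative and has integral at most $C\delta$, replacing $|H|^2$ by $q$ changes $P(a)$ by at most $C\delta$. By \eqref{far}, $|H|\le Ck^{3/2}$ on all faces of $K$ except the bottom. Lemma~\ref{integer} thus shows that $\dist(P(a),\Z)\le C\delta$ for all $a$ outside a set of measure $o(\varrho)$.

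Choose $\xi_i$ with $P(\xi_i)=\frac12$; then $|\xi_i|\le\frac18$ by \eqref{far}. By monotonicity, $P(\xi_i-\varrho/8)\le C\delta$ and $P(\xi_i+\varrho/8)\ge1-C\delta$. Also, the energy of $H$ in $K\cap\{y_1>\varrho/8\}$ is $o(1)$. Hence all but $C\delta$ of its energy in $K$ lies in $\{|y-\xi|\le\varrho/4\}$.

Let $0\le\phi\le1$ be equal to $1$ on this set and supported in $\{|y-\xi|<\varrho\}$, with $|\nabla\phi|\le C/\varrho$. Then $\int\phi q\ge1-C\delta$ for $s=s_1$. By \eqref{transport}, \eqref{cacc} and \eqref{slab}, this integral varies on $J$ by at most $C\varrho^{-1}(k^3\tau)^{1/2}=Ck^{1/15}$. This proves \eqref{tube}. Finally, (a) and \eqref{tube} give $|\xi|\le\varrho+Ck^{4/3}\le k$.

\step3 Next we show that little energy is left outside this tube. Consider a point $(s,y)$ with $|s-s_0|\le\tau/2$ and $\varrho/\delta\le\rho:=|y-\xi|\le\tau/4$. By (c), the ball $B((s,\xi),2\rho)$ has energy at most $(4+2\delta)\rho$. By \eqref{tube}, at least $(1-C\delta)(4\rho-2\varrho)$ of it lies in the tube. The ball $B((s,y),\rho/2)$ is contained in the former ball and misses the tube, so its energy is at most $C\delta\rho$. Lemma~\ref{basic}(iii) gives $|F|^2\le C\delta\rho^{-4}$ at $(s,y)$. For $\tau/4\le\rho\le\frac12$ the same bound follows from \eqref{far}.

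We now fix $\delta$ small, and allow later constants to depend on it. We obtain
\begin{equation}\label{neck}
|F|\le\frac{\eps_1}{4|y-\xi|^{2}},\quad|F|^2\le\frac{Ck^3}{|y-\xi|^{7}}\qquad\text{if }|s-s_0|\le\frac\tau2,\quad\frac\varrho\delta\le|y-\xi|\le\frac12 .
\end{equation}
The second inequality follows from \eqref{far} if $|y-\xi|\ge2C_1k$, and from the first one otherwise.

Apply Lemma~\ref{tail} in coordinates centered at $(s_0,\xi)$, with $R=\tau/2$ and $r_0=\varrho/\delta$, and use \eqref{neck} for $|y-\xi|\ge\tau/2$. For $s\in J'=[s_0-\frac\tau4,s_0+\frac\tau4]$ this yields
\[
\int_{\{r_0\le|y-\xi|\le1/2\}}|y-\xi|\,|F|^2\,dy\le C\varrho+Ck^3\tau^{-2}\le C\varrho .
\]
Estimating the part $|y-\xi|<r_0$ by \eqref{slab}, we conclude that
\begin{equation}\label{moment}
\int_{J'}\int\psi\,|y-\xi|\,|F|^2\,dy\,ds\le C\varrho\tau .
\end{equation}

\step4 We prove that the points $\xi(s_0)$ lie near a straight line. Put
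\[
M(s)=\int\psi|F|^2dy,\qquad\mu(s)=\int\psi\,(0,y_2,y_3,y_4)\,|F|^2dy .
\]
For $\zeta\in C_c^\infty(-\frac12,\frac12)$ and $i\in\{2,3,4\}$, apply \eqref{poh} to the fields
\[
X=\psi\zeta\,\partial_s\qquad\text{and}\qquad X=\psi\,(\zeta'y_i\,\partial_s-\zeta\,\partial_{y_i}).
\]
They have no $\partial_{y_1}$ component. Hence there is no boundary term, and replacing $g_k$ by the Euclidean metric changes the integrand by $O(ky_1|\nabla X||F|^2)$. Apart from terms containing $\nabla\psi$, the Euclidean integrands are $\psi\zeta'(|F|^2-2|E|^2)$ and $\psi\zeta''y_i(|F|^2-2|E|^2)$. By (a) and \eqref{cacc},
\[
\Big|\int\zeta'M\,ds\Big|\le Ck^3\|\zeta'\|_\infty,\qquad\Big|\int\zeta''\mu\,ds\Big|\le Ck^3\|\zeta''\|_\infty .
\]
By duality, $M$ is within $Ck^3$ of a constant $M_0$ in $L^1(-\frac12,\frac12)$, and $M_0\ge\frac12$ by \eqref{one}. Likewise $\|\mu-M_0\ell\|_{L^1}\le Ck^3$ for an affine map $\ell\colon\R\to\{y_1=0\}$. Since $\|\mu\|_{L^1}\le Ck^{3/2}$ by (a) and (c), the coefficients of $\ell$ are $O(k^{3/2})$. Now
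\[
M_0(\ell-\xi)=(M_0\ell-\mu)+(\mu-M\xi)+(M-M_0)\xi ,
\]
so \eqref{moment} gives $\int_{J'}|\ell-\xi|\le C\varrho\tau$. As $\ell-\xi$ is affine, it follows that
\begin{equation}\label{line}
|\ell(s_0)-\xi(s_0)|\le C\varrho\qquad\text{for all }|s_0|\le\tfrac13 .
\end{equation}

\step5 Choose admissible coordinates $(s',y')$ whose axis $\{y'=0\}$ is the graph of $\ell$, using a motion within $Ck^{3/2}$ of the identity. Denote their cylinders by $Z'_r$. By \eqref{line}, there is $C_2\ge2/\delta$ such that $\frac12|y'|\le|y-\xi(s)|\le2|y'|$ at all points of $Z'_{1/4}$ with $|y'|\ge C_2\varrho$. By \eqref{neck}, Lemma~\ref{tail} applies in the new coordinates with $R=\frac14$, $r_0=C_2\varrho$ and $b=Ck^3$. We integrate its conclusion and use (c) for $|y'|<r_0$. For $\theta<\frac18$ we get
\[
\int_{Z'_\theta}|y'|^2|F|^2\le C\varrho^{19/10}+Ck^3\theta^{69/10}=Ck^{3}\big(k^{1/25}+\theta^{69/10}\big).
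\]
Fix $\theta$ with $C\theta^{9/10}\le\frac12$. For small $k$ the right-hand side is at most $\theta^6k^3$, that is, $e'(\theta)\le(\theta k)^3$.

To compare the charges, first replace $\psi(y)$ by $\psi(y'/\theta)$ on the slice $\{s=0\}$, and then pass to the slice $\{s'=0\}$ by Stokes' theorem. Both operations involve $F$ only where $|y|\ge\theta/16$. By \eqref{far}, they change the integral by $O(k^3)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{wall}]
Suppose that such a solution exists. Apply Lemma~\ref{decay} and dilate $Z'_\theta\subset Z_1$ to unit size. Conditions (a) and (c) hold again, with $k$ replaced by $\theta k$. In the $j$-th repetition the tilt and the charge change by at most $C(\theta^jk)^{3/2}$. If $k_0$ is small, these changes add up to less than $\delta/2$, so the procedure never stops. We obtain cylinders of radii $\theta^j$ in $Z_1$, each with charge at least $1-\delta$. But the charge of such a cylinder is at most $C\theta^{4j}\sup_{Z_1}|F|^2$, which tends to zero.
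\end{proof}

\section{Construction of $\Omega$ and $\eta$}

Our domain is a tube built along a planar curve. Where the curve bends, it lies on the boundary, and the tube is on its outer side. Near its ends the curve is straight and lies inside the tube.

Fix a bounded smooth convex domain $D\subset\{x_1>0\}\subset\R^4$ which contains the half-ball $\{|x|<2,\ x_1>0\}$. Choose three even functions on $[-4,4]$ as follows:
\begin{itemize}
\item[(1)] $\kappa=\kappa_0\zeta^2$, where $\kappa_0>0$, $\zeta\in C_c^\infty(-2,2)$ and $\zeta=1$ on $[-1,1]$;
\item[(2)] $h$ is smooth, $0\le h\le1$, $h=0$ on $[-2,2]$, and $h=1$ for $|t|\ge3$;
\item[(3)] $\sigma$ is continuous, $\sigma=1$ on $[-3,3]$, $\sigma(\pm4)=\frac12$, and $\{(t,u):|t|<4,\ |u|<\sigma(t)\}$ is a smooth convex planar domain.
\end{itemize}
Set
\[
\Omega=\{(t,x):|t|<4,\ x\in D_t\},\qquad D_t=\sigma(t)\big(D-h(t)e_1\big),
\]
and $\Pi(t,x)=x-(1-h(t))e_1$. The shear $(t,x)\mapsto(t,\Pi(t,x))$ takes $\Omega$ onto a smooth convex domain, so $\overline\Omega$ is diffeomorphic to a closed ball.

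Let $c$ be a planar unit speed curve whose unit normal $N$ satisfies $N'=\kappa c'$. We fix $\kappa_0$ so small that
\[
(t,x)\mapsto\big(c(t)+x_1N(t),\,x_2,x_3,x_4\big)
\]
embeds $\overline\Omega$ in $\R^5$, and we identify $\Omega$ with its image. The metric of $\R^5$ becomes $g=w^2dt^2+dx^2$ with $w=1+\kappa x_1$. Note that $\kappa x_1\ge0$ on $\Omega$.

Let $G$ be as in Section~2. For $0<\lambda<\frac12$ choose a smooth connection $\alpha_\lambda$ on $\R^4$ which is flat for $|x|\ge\lambda$ and satisfies
\[
\int\ip{F_{\alpha_\lambda}\wedge F_{\alpha_\lambda}}=1,\qquad\int|F_{\alpha_\lambda}|^2\le1+\lambda .
\]
To obtain it, write the basic instanton of size $\mu$ as $\frac{|x|^2}{|x|^2+\mu^2}u^{-1}du$, where $u$ is the unit quaternion $x/|x|$ or its conjugate. Interpolate the scalar factor to $1$ on $\lambda/2<|x|<\lambda$. This changes the energy by $O(\mu^4/\lambda^4)$, and we take $\mu$ small.

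We define $\eta_\lambda$ as the pull-back of $\alpha_\lambda$ by $\Pi|_{\partial\Omega}$. It equals $\alpha_\lambda$ on the two end faces $\{t=\pm4\}$. It is flat on the remaining, lateral part of $\partial\Omega$, where $|\Pi|\ge\frac12$.

\begin{lem}\label{conc}
Let $A\in C^\infty(\overline\Omega)$ solve \eqref{YM} with $\eta=\eta_\lambda$, where $\lambda$ is small. Then $\int_{D_t}q\,dx=1$ for all $t$, and
\[
\int_\Omega|E|^2\le C\lambda,\qquad\int_\Omega(|H|^2-q)\le C\sqrt\lambda,\qquad\int_\Omega|x|^2|F|^2\le C\sqrt\lambda .
\]
\end{lem}

\begin{proof}
The first assertion is \eqref{transport} with $\phi=1$. Put $\eps=\sqrt\lambda$ and
\[
X=X_0+\eps Y,\qquad X_0=\sum x_i\partial_{x_i},\qquad Y=t\,(\partial_t-h'\partial_{x_1}).
\]
On the lateral boundary $X_0\cdot\nu\ge0$, because $D_t$ is convex and $0\in\overline{D_t}$. The field $Y$ is tangent to the lateral boundary for $|t|\le3$. For $|t|\ge3$ we have $Y\cdot\nu\ge0$, because the slices shrink as $|t|$ grows. Hence $T(X,\nu)\le0$ on the lateral boundary. On the end faces $X\cdot\nu=4\eps$, so \eqref{bdry} gives
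\[
\int_{\partial\Omega}T(X,\nu)\le2\,\frac{16\eps^2+\lambda^2}{4\eps}\,(1+\lambda)\le8\eps+C\eps^3 .
\]
Since $\kappa h'=0$, we have
\[
\tfrac12L_Yg=\Big(1+\frac{t\kappa'x_1}w\Big)w^2dt^2-(th')'\,dt\,dx_1 .
\]
Also $|\kappa'|\le C\sqrt\kappa$ by (1). Thus
\[
\ip{T,\nabla Y}_g\ge|H|^2-C\big(|E|^2+|E||H|+\sqrt{\kappa x_1}\,|H|^2\big).
\]
By \eqref{virial}, $\ip{T,\nabla X_0}_g\ge2c_0(|E|^2+\kappa x_1|H|^2)$ for some $c_0>0$. For small $\eps$, Young's inequality gives
\[
\ip{T,\nabla X}_g\ge c_0|E|^2+(\eps-C\eps^2)|H|^2 .
\]
We insert this in \eqref{poh}, and use $w\ge1$ and $\int_\Omega q=8$:
\[
c_0\int_\Omega|E|^2+(\eps-C\eps^2)\Big(8+\int_\Omega(|H|^2-q)\Big)\le8\eps+C\eps^3 .
\]
This proves the first two estimates. By \eqref{transport} with $\phi=|x|^2$, we then have $\big|\int_{D_t}|x|^2q\,dx\big|\le2\lambda^2+C\eps$ for all $t$, and the third estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{five}]
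Let first $G$ be simple and simply connected, and suppose that solutions exist for a sequence $\lambda\to0$. On $Z_1\subset\overline\Omega$ they are wall solutions with $k=\kappa_0$.

Let $0<r\le R\le\frac14$, with $R$ small. By Lemma~\ref{conc}, every slab $\{|t-t_0|<R\}$ has energy at most $2R+o(1)$. We dilate by $1/R$ and use Lemma~\ref{basic}(i). For all wall points $z\in Z_r$ and all $\rho\le R$, this gives
\[
\frac1\rho\int_{B(z,\rho)}|F|^2\le(1+C\kappa_0R)\big(2+o(1)\big).
\]
Fix $R$ with $2C\kappa_0R<\delta$, and then $r$ with $\kappa_0r\le k_0$. As $\lambda\to0$, we have $e(r)\to0$ by Lemma~\ref{conc}, and $Q(r)\to1$ by \eqref{transport} with $\phi=\psi(x/r)$. After dilating $Z_r$ to unit size, we obtain for small $\lambda$ a wall solution with $k=\kappa_0r$ which satisfies (a), (b) and (c). This contradicts Theorem~\ref{wall}.

For a general non-abelian $G$, take $\eta_\lambda$ with values in a simple ideal $\mathfrak g'\subset\mathfrak g$. The $\mathfrak g'$-component of a solution of \eqref{YM} is a Yang--Mills connection for the simply connected group with Lie algebra $\mathfrak g'$. On the boundary it has the same $|F_\top|$ and $\ip{F_\top\wedge F_\top}$ as $\eta_\lambda$. These are the only features of the boundary condition that we have used.
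\end{proof}

\section{Construction of $\beta$}

For $n\ge6$ a topological defect can be inserted at a much smaller cost in energy, and no analysis of strings is needed. In this section $A\in C^\infty(\BB^n)\cap C^1(\overline{\BB}{}^n)$ solves \eqref{YM}. For both metrics we measure it in Euclidean terms, by
\[
\Theta(x,r)=r^{4-n}\int_{B(x,r)}|F|^2,\qquad x\in\S^{n-1}.
\]

\begin{lem}\label{apriori}
For the Euclidean metric we have $\int_{\BB^n}|F|^2\le\int_{\S^{n-1}}|F_\eta|^2$ and, for $r<R$,
\begin{equation}\label{euc}
\Theta(x,r)\le\Theta(x,R)+\int_{\S^{n-1}\cap\{|z-x|<R\}}|z-x|^{4-n}|F_\eta(z)|^2\,dz .
\end{equation}
For the hyperbolic metric we have, for $r\le\frac14$,
\begin{equation}\label{hyp}
\Theta(x,r)\le C\int_{\S^{n-1}}\frac{r^{n-5}}{(r+|z-x|)^{2n-10}}\,|F_\eta(z)|^2\,dz .
\end{equation}
\end{lem}

\begin{proof}
The first bound is \eqref{poh} for the position field. Next, let $\rho=|z-x|$ and $X=\phi(\rho)(z-x)$, where $\phi=(\max(\rho,r)^{4-n}-R^{4-n})_+$. Then
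\begin{align*}
\ip{T,\nabla X}&=(n-4)\phi|F|^2+\rho\phi'\big(|F|^2-2|\iota_{\partial_\rho}F|^2\big)\\
&\ge(n-4)\big(r^{4-n}\mathbf 1_{B(x,r)}-R^{4-n}\mathbf 1_{B(x,R)}\big)|F|^2 .
\end{align*}
On the sphere $X\cdot\nu=\phi\rho^2/2$, so $T(X,\nu)\le2\phi|F_\eta|^2$ by \eqref{bdry}. This proves \eqref{euc}.

In the hyperbolic case let $\rho$ be the distance from $o=(1-r)x$. Let $I(t)=\int_{\{\rho<t\}}\cosh\rho\,|F|^2$, computed in the hyperbolic metric. The field $X=\sinh\rho\,\partial_\rho$ has $\nabla X=\cosh\rho\cdot\mathrm{Id}$. Hence, again in the hyperbolic metric,
\[
(n-4)I(t)\le\sinh t\int_{\{\rho=t\}}|F_\top|^2\le\tanh t\;I'(t).
\]
So $I(t)\sinh^{4-n}t$ is nondecreasing, and it is bounded by the limit of $\sinh^{5-n}t\int_{\{\rho=t\}}|F_\top|^2$. Moving $o$ to the origin by a M\"obius map, we see that this limit equals
\[
P=\int_{\S^{n-1}}\Big(\frac{1-|o|^2}{|z-o|^2}\Big)^{n-5}|F_\eta|^2\,dz,
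\]
which is bounded by the right-hand side of \eqref{hyp}. On the layer of $B(x,r)$ where $2^{-j-1}r<1-|z|\le2^{-j}r$, the function $\cosh\rho$ is comparable to $2^j$. The hyperbolic energy of this layer is comparable to $(2^j/r)^{n-4}$ times its Euclidean energy. The latter is therefore at most $C2^{-j}r^{n-4}P$. Summing over $j\ge0$ gives \eqref{hyp}.
\end{proof}

We now describe the dipole. Write $\xi=(\xi',\xi'')\in\R^{n-1-m}\times\R^m$ and let
\[
\Phi(\xi)=(|\xi|^2-1,\xi'')\in\R^{m+1}.
\]
Zero is a regular value of $\Phi$, and $\Sigma=\Phi^{-1}(0)$ is a sphere of codimension $m+1$ (a pair of points if $m=n-2$). Let $u_0\colon\S^m\to G$ be smooth, not null-homotopic, and equal to the identity element near $(1,0,\dots,0)$. The map $u=u_0(\Phi/|\Phi|)$ is constant for $|\xi|\ge L$, for some $L\ge3$. It is not null-homotopic on a small $m$-sphere $\Gamma$ which links $\Sigma$ once. With a cutoff function $\chi$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$, put
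\[
b_s=\chi(|\Phi|/s^2)\,u^{-1}du .
\]
Uniformly for small $s>0$, we have $|b_s|\le C|\Phi|^{-1}$ and $|\nabla b_s|\le C|\Phi|^{-2}$. Hence $b_s$ is bounded in $L^2$, and also in $W^{1,p}$ because $2p<m+1$. Its curvature is supported in $\{s^2\le|\Phi|\le2s^2\}$, so $\int|F_{b_s}|^2\le Cs^{2(m-3)}\le Cs^2$.

For $a\in\S^{n-1}$ we transfer $b_s,u,\Gamma$ to the sphere by the chart $\xi\mapsto\exp_a(s\xi)$, and call the results $\beta_a,u_a,\Gamma_a$. By scaling,
\begin{equation}\label{size}
\|\beta_a\|^p_{W^{1,p}}\le Cs^{n-1-2p},\qquad\int_{\S^{n-1}}\big(|\beta_a|^2+|F_{\beta_a}|^2\big)\le Cs^{n-3}.
\end{equation}
Let $V_a$ be the $cs$-neighborhood of $\Gamma_a$ in $\S^{n-1}$. We fix $c\in(0,1)$ so small that, for all small $s$, we have $\beta_a=u_a^{-1}du_a$ and $|\beta_a|\le C/s$ on the $2cs$-neighborhood of $\Gamma_a$.

\begin{lem}\label{obstr}
For each $\Lambda$ there is $\eps_2>0$ with the following property. Let $s\le\eps_2$, and suppose that $|\eta-\beta_a|\le\Lambda$ on $V_a$. Then $\Theta(x,r)>\eps_2^2$ for some $x\in V_a$ and some $r\le10Ls$.
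\end{lem}

\begin{proof}
Suppose not. Let $W\supset V_a$ be the cap of radius $Ls$ about $a$. We use the interior estimate of \cite{Na}: if $B(z,2t)$ lies in the interior of $\BB^n$ and $t^{4-n}\int_{B(z,t)}|F|^2$ is small, then $|F(z)|^2\le Ct^{-n}\int_{B(z,t)}|F|^2$. It holds for both metrics, since after rescaling they are uniformly controlled on such balls. It gives
\[
|F((1-t)x)|\le C\eps_2t^{-2}\qquad\text{if } x\in V_a,\ 0<t\le s,\quad\text{or if } x\in W,\ t=s .
\]
Take the exponential gauge on the cap $(1-s)W$ and extend it to the boundary by radial parallel transport. The resulting connection form $A'$ satisfies $|A'|\le C\eps_2/s$ on $(1-s)W$, and its radial derivative is a component of the curvature. Hence
\[
|A'(x)|\le\frac{C\eps_2}r+C\int_0^r|F((1-t)x)|\,dt\qquad\text{for }x\in V_a,\ r\le s .
\]
On $W$ we have $A'=\sigma^{-1}\eta\sigma+\sigma^{-1}d\sigma$ for some $\sigma\in C^1(W,G)$. Therefore the map $v=u_a\sigma$ satisfies $|dv|\le C(|A'|+\Lambda)$ on $V_a$. Let $D(x,r)$ be the cap of radius $r\le cs$ about $x\in\Gamma_a$. By the Cauchy--Schwarz inequality,
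\[
r^{2-n}\int_{D(x,r)}|dv|\le C\big(\eps_2+\Theta(x,2r)^{1/2}+\Lambda s\big)\le C(1+\Lambda)\eps_2 .
\]

We finish by averaging, as in \cite{BN}. Let $v_r(x)$ be the mean of $v$ over $D(x,r)$. For small $\eps_2$, Poincar\'e's inequality shows that $v_r$ takes values in a tubular neighborhood of $G$ for all $r\le cs$. Moreover, $|dv_{cs}|\le C(1+\Lambda)\eps_2/s$ on $\Gamma_a$, so $v_{cs}$ has small oscillation there. Projecting to $G$, we see that $v|_{\Gamma_a}$ is null-homotopic. So is $\sigma|_{\Gamma_a}$, because it extends to $W$. Then $u_a|_{\Gamma_a}$ is null-homotopic too, which is false.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{high}]
Constants may now depend on $U$ and $\Lambda$, but not on $R$ or $s$. For small $R$, choose $N\ge R^{1-n}/C$ points $a_i\in U$ such that the balls of radius $2R$ about them are disjoint and meet the sphere inside $U$. Set
\[
\beta=\sum_{i=1}^N\beta_{a_i},
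\]
where $s$ is small depending on $R$. Since $2p<n-1$, property (i) follows from \eqref{size}.

Let $\eta=\eta_0+\beta$ with $\|\eta_0\|_{C^1}\le\Lambda$. Then $|F_\eta|\le C(1+|\beta|)+|F_\beta|$, so $\int|F_\eta|^2\le C$ for small $s$. For $x\in V_{a_i}$, we treat the regions $|z-x|<cs/2$ and $|z-x|\ge cs/2$ separately and use \eqref{size}. This gives
\[
\int_{\S^{n-1}\cap\{|z-x|<R\}}|z-x|^{4-n}|F_\eta|^2\,dz\le C\big(R^3+s^{-2}s^3+s^{4-n}s^{n-3}\big)\le C(R^3+s).
\]
Suppose that a solution $A$ exists. In the Euclidean case its energy is at most $C$, so one of the balls $B(a_i,2R)$ has energy at most $CR^{n-1}$. For this $i$ we have $\Theta(x,R)\le CR^3$ on $V_{a_i}$, and we apply \eqref{euc}. In the hyperbolic case we take any $i$ and apply \eqref{hyp}. Its kernel is at most $|z-x|^{4-n}$ for $|z-x|<R$, and at most $(r/R^2)^{n-5}$ elsewhere. In both cases
\[
\Theta(x,r)\le C\big(R^3+s+(s/R^2)^{n-5}\big)\qquad\text{for }x\in V_{a_i},\ r\le10Ls .
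\]
If first $R$ and then $s$ are chosen small, independently of $\eta_0$ and $A$, this contradicts Lemma~\ref{obstr}.
\end{proof}

\section{A remark on arbitrary groups in dimension six}

Theorem~\ref{high} says nothing about $\BB^6$ when $\pi_4(G)=0$, as for $G=SU(3)$. A single example can still be obtained from a calibrated cone, cf.\ Tian \cite{Ti}. We compare a solution with the cone over its boundary values, as Knops and Stuart \cite{KS} do in elasticity.

\begin{rem}\label{six}
For every non-abelian $G$ there is a smooth connection $\eta$ on $\S^5\times G$ for which \eqref{YM} has no solution in $C^\infty(\overline{\BB}{}^6)$.
\end{rem}

\begin{proof}
By Theorem~\ref{high} we may assume that $\pi_4(G)=0$, so that every $G$-bundle over $\S^5$ is trivial. The Levi-Civita connection on the bundle $\Lambda^2_-$ over $\mathbb{CP}^2$ has nonzero anti-self-dual curvature. Pull it back to $\mathbb C^3\setminus\{0\}$, lift it to $SU(2)$, and extend the structure group by a nontrivial homomorphism $SU(2)\to G$. We obtain a connection $A_0$ which is the cone over a nonflat connection $\eta$ on $\S^5$. Its curvature is primitive and of type $(1,1)$, that is, $*F_{A_0}=-F_{A_0}\wedge\omega$ for the K\"ahler form $\omega$. Hence $A_0$ and $\eta$ are Yang--Mills.

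Let $A$ be a smooth solution of \eqref{YM}. Every curvature form on $\mathbb C^3$ satisfies $|F|^2dx\ge-\ip{F\wedge F}\wedge\omega$, with equality for $A_0$. Since $\omega$ is exact, Stokes' theorem shows that the right-hand side has the same integral over $\BB^6$ for $A$ and for $A_0$; the origin does not contribute, because $|F_{A_0}|\le C|x|^{-2}$. Combining this with \eqref{poh} for the position field, we get
\[
\int_{\S^5}|F_\eta|^2=2\int_{\BB^6}|F_{A_0}|^2\le2\int_{\BB^6}|F|^2=\int_{\S^5}\big(|F_\eta|^2-|\iota_\nu F|^2\big).
\]
So the one-form $a_j=\sum_ix_iF_{ij}$ vanishes on $\S^5$. The Yang--Mills equation then gives $\nabla_\nu a=d_\eta^*F_\eta=0$ there. The same equation and the Weitzenb\"ock formula give
\[
\Delta_Aa_j=\sum_ix_i\,\Delta_AF_{ij}=\pm2\sum_l[a_l,F_{lj}].
\]
Thus $a$, extended by zero, is of class $C^{1,1}$ and satisfies $|\Delta a|\le C(|a|+|\nabla a|)$. By Aronszajn's unique continuation theorem \cite{Ar}, $a\equiv0$. The Bianchi identity now yields $x\cdot\nabla F+2F=0$, so $|x|^2|F|$ is constant along rays. As $F$ is bounded, it vanishes identically. This is impossible, because $\eta$ is not flat.
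\end{proof}

\end{document}
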